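# Dar's conjecture up to a logarithmic factor, and dimension-free stability of the Brunn–Minkowski inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K,L\subset\mathbb R^n$ be convex bodies of volume one with $|\frac12(K+L)|\le e^{\varepsilon n}$, where $\varepsilon\le\frac12$. We prove that some translate of $L$ meets $K$ in volume at least $\exp(-Cn\sqrt\varepsilon\log^{3/2}(1/\varepsilon))$, with $C$ an absolute constant. This is optimal apart from the logarithm, and it proves Dar's conjecture in every dimension up to a logarithmic factor. It also gives a nearly sharp correlation inequality for all even log-concave measures. Finally, we show that the best constant in the Figalli–Maggi–Pratelli stability inequality for convex bodies has order $n^{-2}$.

## 1. Introduction

Let $K,L\subset\mathbb R^n$, $n\ge2$, be convex bodies, and put $M(K,L)=\max_x|K\cap(L+x)|$. In 1999 Dar [D] conjectured the following strengthening of the Brunn–Minkowski inequality:
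$$|K+L|^{1/n}\ge M(K,L)^{1/n}+\Big(\frac{|K||L|}{M(K,L)}\Big)^{1/n}.$$
Define the *deficit* $\delta\ge0$ and the *overlap defect* $\rho\ge0$ by
$$\Big|\frac{K+L}2\Big|=e^{n\delta}\sqrt{|K||L|},\qquad M(K,L)=e^{-n\rho}\sqrt{|K||L|}.$$
Dar's conjecture is then the dimension-free statement
$$\delta\ge\log\cosh\rho. \tag{1.1}$$
For even $n$, equality holds, with $\rho=s$, for the boxes
$$K=[0,e^{s}]^{n/2}\times[0,e^{-s}]^{n/2},\qquad L=[0,e^{-s}]^{n/2}\times[0,e^{s}]^{n/2}. \tag{1.2}$$

The conjecture is closely related to the log-Brunn–Minkowski inequality. Let $K$ be smooth, positively curved and origin-symmetric, with cone-volume probability measure $\bar V_K$. Let $h_L=(1+sf)h_K$ with $f$ smooth and even. To second order in $s$, the local log-Brunn–Minkowski inequality says $\delta\ge\frac{s^2}8\int f^2d\bar V_K$, while (1.1) says $\delta\ge\frac{s^2}8(\int|f|\,d\bar V_K)^2$.

For the log-Brunn–Minkowski inequality, the local and global forms are equivalent, by Putterman [P] and Chen–Huang–Li–Liu [CHLL]. That inequality has now been proved in [O], and extended to centered bodies, with equality cases, by Liu–Sun–Xiong [LSX]. No such local-to-global principle is known for (1.1).

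### Previous results

Xi and Leng [XL] proved (1.1) in the plane; see also Xi [X]. For $n\ge3$ it is known only for special pairs [D]. The only general dimension-free bound I know of is the Rogers–Shephard type inequality
$$\rho\le\delta+\log2. \tag{1.3}$$
It follows from
$$\frac{|K|^2|L|^2}{|K+L|}\le\|1_K*1_L\|_2^2=\|1_K*1_{-L}\|_2^2\le M(K,L)|K||L|,$$
and it does not force $\rho$ to be small when $\delta$ is small.

For very small deficits there is a stability theory. Let $A(K,L)$ be the least volume of the symmetric difference of unit-volume homothets of $K$ and $L$, and let $\sigma=\max(|K|/|L|,|L|/|K|)$. Let $\gamma^*(n)$ be the best constant in
$$|K+L|^{1/n}\ge\big(|K|^{1/n}+|L|^{1/n}\big)\Big(1+\gamma^*(n)\frac{A(K,L)^2}{\sigma^{1/n}}\Big). \tag{1.4}$$
Figalli, Maggi and Pratelli [FMP] proved $\gamma^*(n)\ge cn^{-14}$. Segal [S] obtained $cn^{-7}$, and Kolesnikov–Milman [KM] obtained $cn^{-5.5}$. Their argument gives $n^{-5}$ up to logarithms when combined with later bounds on the KLS constant; see [B]. Segal observed that Dar's conjecture would give the order $n^{-2}$, which Harutyunyan [Hr] conjectured to be correct. Eldan and Klartag [EK] proved stability estimates of a different kind, in transportation distance.

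By (1.2), no inequality of the form (1.4) gives information when $\delta\gg n^{-2}$.

### New results

Throughout, $c,C$ denote positive absolute constants.

**Theorem 1.** *If $\delta\le\varepsilon$, where $0<\varepsilon\le\frac12$, then*
$$\rho\le C\sqrt\varepsilon\,\log^{3/2}(1/\varepsilon).$$

By (1.2), the exponent $\frac12$ is optimal. The next result is the exact analogue of Dar's inequality with the convex hull in place of the intersection. It is a short consequence of [LSX].

**Theorem 2.** *If $K$ and $L$ have the same centroid and $U=\operatorname{conv}(K\cup L)$, then*
$$|K+L|^{1/n}\ge|U|^{1/n}+\Big(\frac{|K||L|}{|U|}\Big)^{1/n}. \tag{1.5}$$
*Consequently*
$$\frac1{17n^2}\le\gamma^*(n)\le\frac1{8n(n-1)}.$$

**Corollary 3 (Dar's conjecture up to a logarithmic factor).** *For all convex bodies $K,L\subset\mathbb R^n$,*
$$\delta\ge\frac{c\,\log\cosh\rho}{\log^3\big(2+\min\{n,1/\rho\}\big)}.$$

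The Gaussian correlation inequality fails for general even log-concave measures. Theorem 1 gives a substitute.

**Corollary 4.** *Let $\mu$ be a probability measure on $\mathbb R^n$ with an even log-concave density. Let $K,L$ be origin-symmetric convex sets with $\mu(K)\mu(L)\ge e^{-\varepsilon n}$, where $0<\varepsilon\le\frac12$. Then*
$$\mu(K\cap L)\ge\exp\big(-Cn\sqrt\varepsilon\,\log^{3/2}(1/\varepsilon)\big).$$
*The exponent $\frac12$ of $\varepsilon$ cannot be increased.*

I do not prove the exact inequality (1.1), which remains open for $n\ge3$.

### Method

The core of the paper is a four-function inequality, Proposition 3.1, proved by a finite-dimensional maximum principle. We multiply all four functions by a common Gaussian factor and minimize over its covariance and over two base points. If the minimizing covariance were nonzero, every eigenvalue of a certain covariance matrix would be large. Stochastic localization shows that this matrix always has a small eigenvalue. Hence the minimizing covariance is zero, and there the inequality is trivial.

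### Notation and quoted results

We write $Q[u]=\langle Qu,u\rangle$ and $\operatorname{Cov}(U,V)_{ij}=\operatorname{Cov}(U_i,V_j)$. The vector $G$ is standard Gaussian, $\gamma_s$ is the law of $\sqrt s\,G$, and $\gamma=\gamma_1$. The class $\mathcal F_\Lambda$ consists of the convex functions with $\Lambda$-Lipschitz gradient. Convolution with an even mollifier approximates such a function uniformly by smooth members of $\mathcal F_\Lambda$.

We use two results from recent preprints. Theorem 1 uses only (A), and Theorem 2 uses only (B).

**(A)** (Letwin [Le], extending the sharp thin-shell inequality of Chen–Klartag [CK].) If $Y$ is isotropic and log-concave and $H$ is symmetric, then $\operatorname{Var}\langle HY,Y\rangle\le8\|H\|_{HS}^2$. Any absolute constant in place of $8$ would suffice here.

**(B)** ([LSX, Theorem 1.2].) If $P$ and $K$ are convex bodies with centroid at the origin, then
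$$\int\log\frac{h_K}{h_P}\,d\bar V_P\ge\frac1n\log\frac{|K|}{|P|},\qquad d\bar V_P=\frac{h_P\,dS_P}{n|P|}.$$

We also use Prékopa's theorem, Eldan's stochastic localization [E], and the following standard facts about a random vector $Z$ with density $e^{-V}$.

* **Brascamp–Lieb.** If $D^2V\succ0$, then $\operatorname{Var}f(Z)\le\mathbb E\,(D^2V)^{-1}[\nabla f]$.
* **Covariance bounds.** If $0\prec Q\preceq D^2V\preceq Q'$, then $Q'^{-1}\preceq\operatorname{Cov}Z\preceq Q^{-1}$. This follows from the Cramér–Rao and Brascamp–Lieb inequalities.
* **Hargé [Hg].** If $V-\frac12B[\cdot]$ is convex and $B\succ0$, then $\mathbb Ef(Z)\le\mathbb Ef(\mathbb EZ+B^{-1/2}G)$ for every convex $f$.

## 2. Comparison with the Gaussian

The first lemma adapts the stochastic localization argument by which Eldan–Lehec [EL] and Bizeul–Klartag [BK] compare expectations of norms. Allowing an additive error removes the dependence on the dimension.

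**Lemma 2.1.** *There is an absolute constant $\kappa_0\ge20$ with the following property. Let $X$ be a centered log-concave random vector with a density in $\mathbb R^k$, let $f\in\mathcal F_\Lambda$, and let $\kappa\ge\kappa_0$.*

*(a) If $\operatorname{Cov}X\succeq I$, then $\mathbb Ef(G/\kappa)\le\mathbb Ef(X)+\Lambda ke^{-\kappa^2/1000}$.*

*(b) If $\operatorname{Cov}X\preceq I$, then $\mathbb Ef(X/\kappa)\le\mathbb Ef(G)+\Lambda ke^{-\kappa^2/1000}$.*

*Proof.* By approximation, assume that $f$ is smooth and that the law $\mu$ of $X$ has compact support. Eldan's localization [E, §2] is a martingale of probability measures
$$d\mu_t\propto e^{\langle c_t,x\rangle-B_t[x]/2}\,d\mu,\qquad\mu_0=\mu,$$
whose means $a_t$ and covariances $A_t\succ0$ satisfy
$$B_t=\int_0^tA_s^{-1}ds,\qquad da_t=A_t^{1/2}dW_t,\qquad dA_t=\sum_iA_t^{1/2}T_iA_t^{1/2}\,dW_t^i-A_t\,dt.$$
Here $W$ is a Brownian motion, and $T_i=\int Y_i\,Y\otimes Y\,d\mu_t$ with $Y=A_t^{-1/2}(x-a_t)$.

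Fix a unit vector $v$ and put $H=\sum_iv_iT_i$. By (A),
$$\|H\|_{HS}^2=\operatorname{Cov}_{\mu_t}\big(\langle Y,v\rangle,\langle HY,Y\rangle\big)\le\sqrt8\,\|H\|_{HS}.$$
The third-moment tensor is symmetric, so $\|H\|_{HS}^2=\sum_i|T_iv|^2$. Hence $\sum_iT_i^2\preceq8I$.

Let $p\ge1$ be an integer. By Itô's formula, the drifts of $\operatorname{tr}A_t^p$ and $\operatorname{tr}A_t^{-p}$ are, respectively,
$$-p\operatorname{tr}A_t^p+\frac p2\sum_i\sum_{j=1}^{p-1}\operatorname{tr}(A_t^jT_iA_t^{p-j}T_i)$$
and
$$p\operatorname{tr}A_t^{-p}+\frac p2\sum_i\sum_{j=0}^{p}\operatorname{tr}(A_t^{-j}T_iA_t^{j-p}T_i).$$
For $A\succ0$, symmetric $T$ and $0\le j\le p$, we have $\operatorname{tr}(A^jTA^{p-j}T)\le\operatorname{tr}(A^pT^2)$. To see this, diagonalize $A$ and use the arithmetic-geometric mean inequality. So each drift is at most $9p^2$ times the corresponding trace. Since nonnegative local supermartingales are supermartingales,
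$$\mathbb E\operatorname{tr}A_t^{\pm p}\le e^{9p^2t}\operatorname{tr}A_0^{\pm p}.$$

Take $p=\lfloor\kappa^2/400\rfloor$ and $\tau=1/(100p)$. For $a>0$ we have $(\frac12-a)_+\le(2a)^{-p}$ and $(a-2)_+\le2(a/2)^p$. Therefore, for $t\le\tau$,
$$\mathbb E\operatorname{tr}(\tfrac12I-A_t)_+\le ke^{-p/2}\ \text{ in case (a)},\qquad\mathbb E\operatorname{tr}(A_t-2I)_+\le2ke^{-p/2}\ \text{ in case (b)}. \tag{2.1}$$
Write $P_sf(x)=\mathbb Ef(x+\sqrt s\,G)$. This is nondecreasing in $s$, and $0\preceq D^2P_sf\preceq\Lambda I$.

(a) The drift of $P_{(\tau-t)/2}f(a_t)$ is at least $-\frac\Lambda2\operatorname{tr}(\frac12I-A_t)_+$. By Jensen's inequality and (2.1),
$$\mathbb Ef(X)\ge\mathbb Ef(a_\tau)\ge P_{\tau/2}f(0)-\Lambda ke^{-p/2}.$$
Since $\tau/2\ge\kappa^{-2}$, this proves (a) when $\kappa_0$ is large enough.

(b) By operator convexity of the inverse,
$$B_\tau^{-1}\preceq\tau^{-2}\int_0^\tau A_t\,dt\preceq\frac2\tau I+N,\qquad N=\tau^{-2}\int_0^\tau(A_t-2I)_+\,dt.$$
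Hargé's inequality therefore gives
$$\int f\,d\mu_\tau\le P_{2/\tau}f(a_\tau)+\tfrac\Lambda2\operatorname{tr}N.$$
The drift of $P_{2/\tau+2(\tau-t)}f(a_t)$ is at most $\frac\Lambda2\operatorname{tr}(A_t-2I)_+$. Taking expectations and using (2.1),
$$\mathbb Ef(X)\le P_{2/\tau+2\tau}f(0)+\Lambda k(\tau+\tau^{-1})e^{-p/2}.$$
Now $2/\tau+2\tau\le\kappa^2$, and $(\tau+\tau^{-1})e^{-p/2}\le e^{-\kappa^2/1000}$ when $\kappa_0$ is large enough. Applying the last display to $f(\cdot/\kappa)$ proves (b). ∎

**Lemma 2.2 (a small eigenvalue).** *Let $\Lambda\ge2$, let $\varphi,\psi\in\mathcal F_\Lambda$ be functions on $\mathbb R^k$, $k\ge1$, and let $Q\succeq I$. Let $Z$ be a centered random vector with density proportional to*
$$\exp\big(\langle\xi,z\rangle-\tfrac12(\varphi+\psi)(z)-\tfrac12Q[z]\big).$$
*Then the matrix $R=\frac12\operatorname{Cov}(\nabla\varphi(Z)-\nabla\psi(Z),Z)$ has a complex eigenvalue of modulus at most $\beta:=C\log\Lambda$.*

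*Proof.* Let $\Sigma=\operatorname{Cov}Z\preceq I$ and $X=\Sigma^{-1/2}Z$. The function $\hat\varphi=\varphi\circ\Sigma^{1/2}$ lies in $\mathcal F_\Lambda$. Put $N_\varphi=\operatorname{Cov}(\nabla\hat\varphi(X),X)$, and define $N_\psi$ in the same way. Then $R$ is similar to $\frac12(N_\varphi-N_\psi)$. Integration by parts gives
$$\tfrac12\operatorname{tr}(N_\varphi+N_\psi)=k-\operatorname{tr}(Q\Sigma)\le k.$$

Take $\kappa^2=\max\{\kappa_0^2,1000\log(2\Lambda)\}$, and let $O$ be an orthogonal matrix. Convexity of $\hat\varphi$ gives
$$\kappa^{-2}\operatorname{tr}(O^TN_\varphi)-\operatorname{tr}N_\varphi\le\mathbb E\hat\varphi(OX/\kappa^2)-\mathbb E\hat\varphi(X).$$
Apply Lemma 2.1(b) to $OX$ and $\hat\varphi(\cdot/\kappa)$, and then Lemma 2.1(a) to $X$ and $\hat\varphi$. This shows that the right side is at most $2\Lambda ke^{-\kappa^2/1000}\le k$.

Maximizing over $O$, we find that the trace norm of $N_\varphi$ is at most $\kappa^2(\operatorname{tr}N_\varphi+k)$. The same holds for $\psi$. So $\frac12(N_\varphi-N_\psi)$ has trace norm at most $2\kappa^2k$, and $|\det R|^{1/k}\le2\kappa^2$. ∎

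We shall also use an elementary shift inequality. For a Borel set $B$ and a vector $v$, Cauchy–Schwarz gives $\gamma_s(B)^2\le\gamma_s(B-v)e^{|v|^2/s}$. Let $A,B$ be convex bodies, and take $v=z-x$, where $x$ is the point of $A$ nearest to $z$. Then
$$\gamma_s(B)^2\,e^{-\operatorname{dist}(z,A)^2/s}\le\gamma_s(A+B-z). \tag{2.2}$$

**Lemma 2.3.** *There is an absolute constant $T_0$ with the following property. If the uniform distribution on a convex body $K\subset\mathbb R^n$ is centered and has covariance $\succeq I$, then $\gamma(TK)\ge e^{-n/T}$ for all $T\ge T_0$.*

*Proof.* Put $\alpha(T)=-\log\gamma(TK)$. For $T\ge\kappa_0$, Lemma 2.1(a) with $f=\operatorname{dist}(\cdot,K)^2\in\mathcal F_2$ gives
$$\mathbb E\operatorname{dist}(G,TK)^2\le2nT^2e^{-T^2/1000}.$$
Apply (2.2) with $A=B=TK$ and $s=1/16$, and integrate in $z$ against $\gamma$. The right side becomes $\gamma_{17/16}(2TK)\le\gamma(2TK)$. Jensen's inequality on the left side yields
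$$\alpha(2T)\le2\alpha(4T)+32nT^2e^{-T^2/1000}.$$
Since $K$ contains a neighborhood of the origin, $2^j\alpha(2^{j+1}T)\to0$. Iterating,
$$\alpha(2T)\le32nT^2\sum_{j\ge0}8^je^{-4^jT^2/1000}.$$
This is at most $n/(2T)$ once $T$ exceeds an absolute constant. ∎

## 3. A four-function inequality

For a convex function $V$, put
$$\mathcal Z(V)=\inf_\xi\log\int e^{\langle\xi,z\rangle-V(z)}\,dz.$$
This optimized partition function is also used in [LSX]. If $V$ is finite and strongly convex, the infimum is attained at the unique $\xi$ for which the probability density proportional to $e^{\langle\xi,z\rangle-V(z)}$ is centered. We call this density the *centered tilt* of $V$.

**Proposition 3.1.** *Let $\Lambda\ge2$ and $r,t>0$, and put $q(z)=\frac t2|z|^2$. Suppose that $\varphi,\psi,\chi\in\mathcal F_{\Lambda t}$ satisfy*
$$\chi\Big(\frac{x+y}2\Big)\le\frac{\varphi(x)+\psi(y)}2\qquad(x,y\in\mathbb R^n). \tag{3.1}$$
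*Then*
$$\mathcal Z(\chi+q)+r\,\mathcal Z\Big(\frac{\varphi+\psi}2+q\Big)\ge\frac{1+r}2\big(\mathcal Z(\varphi+q)+\mathcal Z(\psi+q)\big)-Cnr^2\log^3\Lambda.$$

What matters is that the error is quadratic in $r$. The proof rests on the following computation.

**Lemma 3.2.** *Let $f,g\in\mathcal F_\Lambda$ be smooth, let $Q\succ0$, and let $a,b,u$ be vectors. Put $m=\frac{a+b}2$, $w=\frac{a-b}2$, and*
$$F(s,\tau)=\mathcal Z\Big(\tfrac12f(\cdot+sa)+\tfrac12g(\cdot+sb)+\tfrac12Q[\cdot]+\tfrac\tau2\langle u,\cdot\rangle^2\Big).$$
*Let $Z$ be distributed according to the centered tilt at $s=\tau=0$. Put $\Sigma=\operatorname{Cov}Z$ and $R=\frac12\operatorname{Cov}(\nabla f(Z)-\nabla g(Z),Z)$. Then*
$$\mathcal DF:=(\partial_s^2+2\partial_\tau)F(0,0)\le Q[m]+Q[w]-2\langle m,u\rangle-2\langle w,Ru\rangle.$$
*Equality holds if $f=g$ and $a=b=\Sigma u$.*

*Proof.* The bounded Hessians and the Gaussian factor justify differentiation under the integral. By the implicit function theorem, $F$ is $C^2$ near the origin, and $2\partial_\tau F(0,0)=-\Sigma[u]$.

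Put $\tilde f=f+\frac12Q[\cdot]$, $\tilde g=g+\frac12Q[\cdot]$, and
$$\ell(s,\xi)=\log\int\exp\big(\langle\xi,z\rangle-\tfrac12\tilde f(z+sa)-\tfrac12\tilde g(z+sb)\big)\,dz.$$
Expanding the quadratic terms and absorbing the linear term into $\xi$ gives
$$F(s,0)=\tfrac{s^2}2\big(Q[m]+Q[w]\big)+\min_\xi\ell(s,\xi).$$
At $s=0$ and the minimizing $\xi$,
$$\frac{d^2}{ds^2}\min_\xi\ell=\min_v\big(\partial_s^2\ell+2\langle\partial_s\nabla_\xi\ell,v\rangle+\Sigma[v]\big). \tag{3.2}$$
By Prékopa's theorem, $\partial_s^2\ell\le0$. Integration by parts gives $\operatorname{Cov}(\frac12\nabla(\tilde f+\tilde g)(Z),Z)=I$, so
$$\langle\partial_s\nabla_\xi\ell,v\rangle=-\langle m,v\rangle-\langle w,Rv\rangle.$$
Taking $v=u$ in (3.2) proves the inequality.

If $f=g$ and $a=b$, then $\ell(s,\xi)=\ell(0,\xi)-s\langle a,\xi\rangle$. Hence $\partial_s^2\ell=0$, and the minimum in (3.2) is attained at $v=\Sigma^{-1}a$. This gives the equality case. ∎

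*Proof of Proposition 3.1.* The coefficients $1,r,-\frac{1+r}2,-\frac{1+r}2$ of the four terms sum to zero. We may therefore rescale and assume $t=1$. Convolving all three functions with the same even mollifier preserves (3.1), so we may also assume that they are smooth.

**Step 1: the extremal problem.** For $0\preceq\Gamma\preceq I$ and $f\in\mathcal F_\Lambda$, put
$$\mathcal Z_\Gamma(f)=\inf_\xi\log\mathbb E\,e^{\langle\xi,G\rangle-f(\Gamma^{1/2}G)}.$$
Write $f(z)=f(0)+\langle\nabla f(0),z\rangle+f_0(z)$, so that $0\le f_0\le\frac\Lambda2|z|^2$. The linear term is absorbed into $\xi$. The quantity $\log\mathbb Ee^{\langle\xi,G\rangle-f_0(\Gamma^{1/2}G)}$ is nonpositive at $\xi=0$, and is always at least
$$\frac{|\xi|^2}{2(1+\Lambda)}-\frac n2\log(1+\Lambda).$$
So its infimum may be taken over a fixed ball, and
$$-\tfrac n2\log(1+\Lambda)\le\mathcal Z_\Gamma(f)+f(0)\le0,\qquad\mathcal Z_0(f)=-f(0). \tag{3.3}$$

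Write $\varphi_x=\varphi(x+\cdot)$, and similarly for $\psi$ and $\chi$. Define
$$\Psi(x,y,\Gamma)=\mathcal Z_\Gamma\big(\chi_{\frac{x+y}2}\big)+r\,\mathcal Z_\Gamma\Big(\frac{\varphi_x+\psi_y}2\Big)-\frac{1+r}2\big(\mathcal Z_\Gamma(\varphi_x)+\mathcal Z_\Gamma(\psi_y)\big).$$
Since the infima are taken over a fixed ball, $\Psi$ is continuous by dominated convergence. By (3.1) and (3.3), it is bounded below, and
$$\Psi(x,y,0)=\frac{\varphi(x)+\psi(y)}2-\chi\Big(\frac{x+y}2\Big)\ge0. \tag{3.4}$$
With $\beta$ as in Lemma 2.2, the function
$$\Phi(x,y,\Gamma)=\Psi(x,y,\Gamma)+r^2(\beta^2+30)\log\det(I+\Lambda\Gamma)+r^2(|x|^2+|y|^2)$$
therefore attains its minimum on $\mathbb R^n\times\mathbb R^n\times\{0\preceq\Gamma\preceq I\}$.

We claim that $\Gamma=0$ at a minimum point. Then (3.4) gives $\Phi\ge0$ everywhere, and $\Phi(0,0,I)\ge0$ is the assertion of the proposition.

**Step 2: the variation.** Suppose that $(x,y,\Gamma)$ is a minimum point with $\Gamma\ne0$. Let $E$ be the range of $\Gamma$. From now on, all vectors and matrices live on $E$, and $\varphi_x,\psi_y,\chi_{(x+y)/2}$ are restricted to $E$. Put $Q=\Gamma^{-1}\succeq I$. Then $\mathcal Z_\Gamma(f)$ equals $\mathcal Z(f+\frac12Q[\cdot])$, computed on $E$, plus a constant depending only on $Q$. These constants cancel in $\Psi$.

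Let $\Sigma_1,\Sigma_2$ be the covariances of the centered tilts of $\varphi_x+\frac12Q[\cdot]$ and $\psi_y+\frac12Q[\cdot]$. Put
$$h=\tfrac12(\varphi_x+\psi_y),\qquad g=\tfrac12(\varphi_x-\psi_y).$$
Let $Z$ be distributed according to the centered tilt of $h+\frac12Q[\cdot]$, and let $R=\operatorname{Cov}(\nabla g(Z),Z)$.

Fix $u\in E$. Put $a=\Sigma_1u$, $b=\Sigma_2u$, $m=\frac{a+b}2$ and $w=\frac{a-b}2$. Consider the variation
$$x\mapsto x+sa,\qquad y\mapsto y+sb,\qquad Q\mapsto Q+\tau\,u\otimes u\qquad(s\in\mathbb R,\ \tau\ge0).$$
It is admissible, so minimality gives $\mathcal D\Phi\ge0$. Apply Lemma 3.2 to the four terms of $\Psi$, using the equality case for the two terms with negative coefficients:
$$\begin{aligned}\mathcal D\Psi&\le Q[m]-2\langle m,u\rangle+r\big(Q[m]+Q[w]-2\langle m,u\rangle-2\langle w,Ru\rangle\big)\\&\qquad-\tfrac{1+r}2\big(Q[a]+Q[b]-2\langle a+b,u\rangle\big)\\&=-Q[w]-2r\langle w,Ru\rangle\\&\le r^2\,\Gamma[Ru].\end{aligned}$$
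The $\tau$-derivative of $\log\det(I+\Lambda\Gamma)$ is $-\Pi[u]$, where
$$\Pi=Q^{-1}-(Q+\Lambda I)^{-1}=\Lambda\Gamma^2(I+\Lambda\Gamma)^{-1}\succ0.$$
Thus $\mathcal D\Phi\ge0$ implies
$$2(\beta^2+30)\,\Pi[u]\le\Gamma[Ru]+2(|a|^2+|b|^2). \tag{3.5}$$

**Step 3: two estimates.** The covariance bounds give $0\preceq\Gamma-\Sigma_i\preceq\Pi\preceq I$. Hence $|(\Gamma-\Sigma_i)u|^2\le\Pi[u]$. Also $\Gamma^2\preceq2\Pi$. It follows that
$$|a|^2\le6\Pi[u],\qquad|b|^2\le6\Pi[u]. \tag{3.6}$$

Next, the potential of $Z$ has Hessian at least $\frac12D^2\varphi_x$. The Brascamp–Lieb inequality therefore gives
$$\operatorname{Cov}\nabla\varphi_x(Z)\preceq2\,\mathbb ED^2\varphi_x(Z)\preceq2\Lambda I.$$
The same bound holds for $\psi_y$, and hence for $g$ and $h$. By Cauchy–Schwarz and $\operatorname{Cov}Z\preceq\Gamma$,
$$|Ru|^2\le2\Lambda\,\Gamma[u].$$
Integration by parts gives $RQ=\mathbb ED^2g(Z)-\operatorname{Cov}(\nabla g(Z),\nabla h(Z))$. This matrix has norm at most $3\Lambda$, so
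$$|Ru|^2\le9\Lambda^2|\Gamma u|^2.$$

Split $u=u'+u''$ along the spectral subspaces $\{\Lambda\Gamma\ge1\}$ and $\{\Lambda\Gamma<1\}$. We have $\Gamma\preceq2\Pi$ on the first subspace and $\Lambda\Gamma^2\preceq2\Pi$ on the second. Using the first bound on $R$ for $u'$ and the second for $u''$,
$$|Ru|^2\le4\Lambda\,\Gamma[u']+18\Lambda^2|\Gamma u''|^2\le36\Lambda\,\Pi[u].$$
Since $\Gamma-\Pi=(Q+\Lambda I)^{-1}\preceq\Lambda^{-1}I$, we obtain
$$\Gamma[Ru]\le\Pi[Ru]+36\,\Pi[u]. \tag{3.7}$$

**Step 4: the contradiction.** Combining (3.5), (3.6) and (3.7),
$$\Pi[Ru]\ge2\beta^2\,\Pi[u]\qquad\text{for all }u\in E.$$
Apply this to the real and imaginary parts of a complex eigenvector of $R$, and add. Since $\Pi\succ0$, every eigenvalue of $R$ has modulus at least $\sqrt2\,\beta$. This contradicts Lemma 2.2, so $\Gamma=0$. ∎

## 4. Proof of Theorem 1

By (1.3), we may assume that $\varepsilon$ is smaller than a suitable absolute constant. In particular, assume $1/\varepsilon\ge T_0$.

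Let $X$ and $Y$ be independent and uniformly distributed on $K$ and $L$, with covariances $\Sigma_K$ and $\Sigma_L$. The numbers $\delta$ and $\rho$ are unchanged by separate translations of $K$ and $L$, and by a common invertible linear map. So we may assume
$$\mathbb EX=\mathbb EY=0,\qquad\Sigma_K^{-1}+\Sigma_L^{-1}=I. \tag{4.1}$$
In particular, $\Sigma_K\succeq I$ and $\Sigma_L\succeq I$.

Put $S=\frac12(K+L)$, $v=\sqrt{|K||L|}$, $s=\varepsilon^4$ and $t=\varepsilon^3$. Define
$$\varphi=\tfrac2s\operatorname{dist}(\cdot,K)^2,\qquad\psi=\tfrac2s\operatorname{dist}(\cdot,L)^2,\qquad\chi=\tfrac2s\operatorname{dist}(\cdot,S)^2.$$
These functions satisfy the hypotheses of Proposition 3.1 with $\Lambda=4\varepsilon^{-7}$. We estimate the four terms in that proposition.

**Upper bounds.** Lemma 2.3 gives $\gamma_s(\varepsilon K)=\gamma(K/\varepsilon)\ge e^{-n\varepsilon}$, and the same for $L$. Apply (2.2) with $(A,B)=(K,\varepsilon K)$ and with $(A,B)=(L,\varepsilon L)$. This gives
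$$\int e^{-(\varphi+\psi)/2}\le e^{4n\varepsilon}\int\gamma_s\big((1+\varepsilon)K-z\big)\,\gamma_s\big((1+\varepsilon)L-z\big)\,dz.$$
By Fubini's theorem, the last integral is an average of volumes of intersections of translates of $(1+\varepsilon)K$ and $(1+\varepsilon)L$. So it is at most $(1+\varepsilon)^nM(K,L)$.

Next apply (2.2) with $(A,B)=(S,\varepsilon K)$. Since $K\subset2S$,
$$\int e^{-\chi}\le e^{2n\varepsilon}|S+\varepsilon K|\le e^{4n\varepsilon}|S|\le e^{5n\varepsilon}v.$$
Taking $\xi=0$ in the definition of $\mathcal Z$ and dropping $q\ge0$, we obtain
$$\mathcal Z(\chi+q)\le\log v+5n\varepsilon,\qquad\mathcal Z\Big(\frac{\varphi+\psi}2+q\Big)\le\log v-n\rho+5n\varepsilon. \tag{4.2}$$

**Lower bounds.** For $a\in\operatorname{int}K$, let
$$J(a)=\inf_\xi\log\int_Ke^{\langle\xi,x-a\rangle-\frac t2|x-a|^2}\,dx.$$
By Prékopa's theorem, $J$ is an infimum of concave functions, so it is concave. Since $\varphi=0$ on $K$, we have $\mathcal Z(\varphi+q)\ge J(0)$.

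Write $\mathsf h$ for differential entropy. If a random vector $X'$ in $K$ has a density and has mean $a$, Jensen's inequality gives
$$J(a)\ge\mathsf h(X')-\tfrac t2\operatorname{tr}\operatorname{Cov}X'.$$
Apply this to the conditional law of $X$ given $W=Y+\varepsilon X$. With $\Delta=\mathbb E\operatorname{Cov}(X\mid W)$, concavity of $J$ gives
$$J(0)\ge\mathbb E\,J\big(\mathbb E[X\mid W]\big)\ge\mathsf h(X\mid W)-\tfrac t2\operatorname{tr}\Delta.$$
The entropy term satisfies
$$\mathsf h(X\mid W)=\mathsf h(X)+\mathsf h(Y)-\mathsf h(W)\ge2\log v-\log|L+\varepsilon K|.$$
For the covariance term, we have both $\Delta\preceq\Sigma_K$ and
$$\Delta=\varepsilon^{-2}\,\mathbb E\operatorname{Cov}(Y\mid W)\preceq\varepsilon^{-2}\Sigma_L.$$
By (4.1),
$$\operatorname{tr}\Delta=\operatorname{tr}(\Sigma_K^{-1}\Delta)+\operatorname{tr}(\Sigma_L^{-1}\Delta)\le2n\varepsilon^{-2}.$$
Hence
$$\mathcal Z(\varphi+q)\ge2\log v-\log|L+\varepsilon K|-n\varepsilon.$$
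The same holds for $\psi$, with $K$ and $L$ exchanged.

The Minkowski average of $L+\varepsilon K$ and $K+\varepsilon L$ is $(1+\varepsilon)S$. So the Brunn–Minkowski inequality gives
$$|L+\varepsilon K|\,|K+\varepsilon L|\le|(1+\varepsilon)S|^2\le e^{4n\varepsilon}v^2.$$
Therefore
$$\tfrac12\big(\mathcal Z(\varphi+q)+\mathcal Z(\psi+q)\big)\ge\log v-3n\varepsilon. \tag{4.3}$$

**Conclusion.** Insert (4.2) and (4.3) into Proposition 3.1. The terms $\log v$ cancel, and for every $r>0$ we get
$$r\rho\le8(1+r)\varepsilon+Cr^2\log^3(1/\varepsilon).$$
The choice $r=\sqrt\varepsilon\,\log^{-3/2}(1/\varepsilon)\le1$ proves the theorem. ∎

## 5. The remaining results

*Proof of Theorem 2.* Put the common centroid at the origin. Let $k,l,u,p$ be the $n$-th roots of the volumes of $K,L,U,K+L$. Let $P$ be the centered translate of $K+L$, and put $a=h_K/h_P$ and $b=h_L/h_P$.

Mixed volumes are translation invariant, so $\int(a+b)\,d\bar V_P=1$. Since $h_U=\max(h_K,h_L)$, Minkowski's first inequality gives
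$$\theta:=\int\max(a,b)\,d\bar V_P=\frac{V(P[n-1],U)}{|P|}\ge\frac up.$$
By Jensen's inequality and (B),
$$\theta(1-\theta)=\int\max(a,b)\,d\bar V_P\int\min(a,b)\,d\bar V_P\ge\exp\int\log(ab)\,d\bar V_P\ge\frac{kl}{p^2}.$$
Thus $p\ge p\theta+kl/(p\theta)$. The function $x+kl/x$ increases for $x\ge\sqrt{kl}$, and $p\theta\ge u\ge\sqrt{kl}$. This proves (1.5).

Now let $K,L$ be arbitrary, and translate them to have a common centroid. Then
$$|U|\ge|K|+|L|-M(K,L)\ge(2-e^{-n\rho})\sqrt{|K||L|}.$$
So (1.5) gives, for all convex bodies,
$$e^\delta\ge\cosh\Big(\frac1n\log\big(2-e^{-n\rho}\big)\Big). \tag{5.1}$$

To bound $\gamma^*(n)$, write $A=A(K,L)\in[0,2]$ and
$$F(\lambda)=\big|(1-\lambda)K/k+\lambda L/l\big|^{1/n}.$$
For the unit-volume pair $K/k$, $L/l$, we have $2-e^{-n\rho}=1+A/2$. Since $\log(1+A/2)\ge\frac{\log2}2A$, inequality (5.1) gives
$$F(\tfrac12)-1\ge\frac{\log^2(1+A/2)}{2n^2}\ge\frac{A^2}{17n^2}.$$
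The function $F$ is concave, and $F(0)=F(1)=1$. With $\lambda=l/(k+l)$, it follows that
$$\frac{|K+L|^{1/n}}{k+l}-1=F(\lambda)-1\ge2\min(\lambda,1-\lambda)\big(F(\tfrac12)-1\big)\ge\frac{A^2}{17n^2\sigma^{1/n}}.$$
This is the lower bound on $\gamma^*(n)$.

For the upper bound, let $s\to0$ in (1.2). For even $n$ we have $A\sim2ns$ and $e^\delta-1\sim s^2/2$, so $\gamma^*(n)\le1/(8n^2)$. For odd $n$, multiply the $(n-1)$-dimensional example by $[0,1]$. Then $A\sim2(n-1)s$ and $e^\delta-1\sim\frac{n-1}{2n}s^2$, so $\gamma^*(n)\le1/(8n(n-1))$. ∎

*Proof of Corollary 3.* We use $\log\cosh\rho\le\min(\rho,\rho^2/2)$ and consider three ranges.

If $\rho\ge2$, then (1.3) gives $\delta\ge\rho/2$.

If $\rho\le1/n$, concavity of $x\mapsto\log(2-e^{-x})$ gives $\frac1n\log(2-e^{-n\rho})\ge\rho\log(2-e^{-1})$. So (5.1) gives $\delta\ge c\rho^2$.

If $1/n<\rho<2$, put $\varepsilon=c_0\rho^2/\log^3(2+1/\rho)$. For a sufficiently small absolute constant $c_0$, we have $\varepsilon\le\frac12$ and $C\sqrt\varepsilon\log^{3/2}(1/\varepsilon)<\rho$. Theorem 1 then forces $\delta>\varepsilon$. ∎

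*Proof of Corollary 4.* Let $f$ be an even log-concave function with $0<\int f<\infty$. Let $B(f)$ be the set with radial function
$$\theta\mapsto\Big(n\int_0^\infty s^{n-1}f(s\theta)\,ds\Big)^{1/n}.$$
By Ball's theorem [Ba], $B(f)$ is an origin-symmetric convex body, and its volume is $\int f$.

Take $f$ to be the density of $\mu$, and put $K'=B(f1_K)$ and $L'=B(f1_L)$. Along each ray, one of the two intervals cut out by $K$ and $L$ contains the other. Hence $K'\cap L'=B(f1_{K\cap L})$. The function $x\mapsto|K'\cap(L'+x)|$ is even and log-concave, so it is maximal at the origin. Thus $M(K',L')=\mu(K\cap L)$.

Both $K'$ and $L'$ lie in $B(f)$, which has volume one. So the pair $K',L'$ has deficit at most $\varepsilon$, and Theorem 1 gives the inequality.

For sharpness, let $n=2m$, and let $\mu$ be uniform on $\{(x,y)\in\mathbb R^m\times\mathbb R^m:|x|+|y|\le1\}$. For $0<s<\frac12$, take
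$$K=\{|x|\le\tfrac{1-s}2\},\qquad L=\{|y|\le\tfrac{1-s}2\}.$$
Put $b_m=\binom{2m}m4^{-m}$, so that $\frac1{n+1}\le b_m\le1$. Then
$$\mu(K)=\mu(L)\ge b_m(1-s^2)^m,\qquad\mu(K\cap L)=b_m(1-s)^n\le e^{-sn}.$$
For large $n$, the hypothesis holds with $\varepsilon=2s^2$, while $\mu(K\cap L)\le e^{-n\sqrt{\varepsilon/2}}$. ∎
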